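\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}

\theoremstyle{definition}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Zh}{\mathbb{Z}[\tfrac12]}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\hG}{\widehat{G}}
\newcommand{\sym}{\operatorname{Sym}}
\newcommand{\alt}{\operatorname{Alt}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}

\title[Finitely Presented Simple Groups with McDuff Factors]{Finitely Presented Simple Groups with Non-amenable McDuff Factors}
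\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct finitely presented simple groups that are inner amenable but not amenable. This settles the finitely presented form of a question of Olshanskii, which Kerr and Tucker-Drob answered for finitely generated groups. For each $n\ge 3$, our group $G_n$ is a topological full group built from the Houghton group $H_n$, and it consists of the measure-preserving elements of a twisted Brin--Thompson group. We prove that $G_n$ is C$^*$-simple, and we prove that $L(G_n)$ is McDuff by exponentiating sums over F\o lner sets, following Bashwinger and DeBonis. Finite presentability comes from a general criterion for full groups associated to permutation groups that contain the finitary symmetric group. As a consequence, we also obtain finitely presented simple sofic groups which are not limits of amenable groups.
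\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsubsection*{\textbf{Simple Groups and Inner Amenability}}
A countable group is \emph{inner amenable} if it carries an atomless conjugation-invariant mean. By a theorem of Effros \cite{Eff75}, an ICC group $G$ is inner amenable whenever the II$_1$ factor $L(G)$ has property Gamma, and in particular whenever $L(G)$ is McDuff. The easiest non-amenable examples owe this property to a direct factor or to a normal subgroup. Olshanskii asked whether a finitely generated \emph{simple} group can be inner amenable without being amenable. Kerr and Tucker-Drob \cite{KT23} answered this with dynamical alternating groups, whose factors have property Gamma, and Kerr and Petrakos \cite{KP25} later showed that these factors are McDuff. Neither paper produces a finitely presented example, which leaves the following.

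\begin{question}\label{ques:main}
Is there a finitely presented simple group which is inner amenable but not amenable? Can its von Neumann algebra be McDuff?
\end{question}

The familiar candidates all fail. Thompson's group $F$ is finitely presented and $L(F)$ is McDuff \cite{Jol98}, but $F$ is not simple, and its simple commutator subgroup is not finitely generated. Thompson's groups $T$ and $V$ are not inner amenable \cite{HO17}, nor are the Higman--Thompson groups $T_d$ and $V_d$ \cite{BZ22}, nor are simple groups with property (T). An infinite finitely presented simple group that is \emph{amenable} was recently constructed in \cite{OAI26}. Its factor is the hyperfinite one, so it does not answer Question~\ref{ques:main}, and we make no use of it. To our knowledge, no non-amenable example was known.

Our examples are easy to describe. Regard a point of the Cantor cube $(\{0,1\}^{\N})^n$ as $n$ stacks of binary digits. Let $G_n$ be the group of homeomorphisms which, locally, remove finitely many digits from the tops of the stacks, permute the stacks, and then put back the same \emph{total} number of digits. Dropping the condition on the total gives a twisted Brin--Thompson group of Belk and Zaremsky \cite{BeZ22}, and $G_n$ is its subgroup of measure-preserving elements. With two stacks and no permutation, one gets a group of reversible Turing machines in the sense of \cite{BKS16}.

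\begin{introthm}[Theorem \ref{thm:examples}]\label{main:examples}
For every $n\ge 3$, the group $G_n$ is finitely presented and simple, and $L(G_n)$ is a McDuff factor. Moreover, $G_n$ contains a non-abelian free group and is C$^*$-simple. The groups $G_n$ are pairwise non-isomorphic.
\end{introthm}

\subsubsection*{\textbf{F\o lner Sums and the McDuff Property}}
Our starting point is the work of Bashwinger and DeBonis \cite{BD26} on Houghton-like groups. They observe that if a permutation group acts amenably and contains the finitary symmetric group $S_\infty$, then a normalized sum of transpositions over a F\o lner set is almost central in the $2$-norm. Exponentiating this unbounded sum yields a central sequence. Their groups have $S_\infty$ as a proper normal subgroup, so they are not simple.

We keep their permutation groups but let them permute coordinates instead of points. Let $\Omega$ be a countably infinite set, let $S_\infty(\Omega)\le\Gamma\le\sym(\Omega)$ be a countable group, and let $Q=\Gamma/S_\infty(\Omega)$ be its group of germs at infinity. The wreath product $(\Z/2)\wr_\Omega\Gamma$ acts on $\{0,1\}^\Omega$, and we write $M_N(\Gamma)$ for the associated topological full group on $N$ copies of this space (Definition~\ref{def:M}). The group $G_n$ arises when $\Gamma$ is a finite extension of the Houghton group $H_n$. The finitary permutations no longer form a normal subgroup of $M_N(\Gamma)$, but F\o lner sums are still available.

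\begin{introthm}[Theorem \ref{thm:McDuff}]\label{main:McDuff}
If $Q$ is amenable, then $L(M_N(\Gamma))$ is a McDuff factor for every $N\ge1$.
\end{introthm}

Theorem~\ref{main:McDuff} is very close to the results of \cite{KT23,KP25} on topologically free actions of amenable groups, and we borrow from those papers the use of disjoint neighborhoods along a F\o lner set. Our actions are not topologically free, so we give a direct proof. The sums of \cite{BD26} have uniformly small summands and give property Gamma. We use summands of norm one with small support, and then two such sums fail to commute in the limit.

\subsubsection*{\textbf{Finite Presentability}}
The main new point is that the class of groups in Theorem~\ref{main:McDuff} contains finitely presented simple groups. The usual arguments for Thompson-like groups rescale small pieces of the Cantor set to large ones, and this is impossible when a probability measure is preserved. We prove the following instead.

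\begin{introthm}[Theorem \ref{thm:simple} and Theorem \ref{thm:fp}]\label{main:fp}
Suppose that $\Gamma$ is finitely presented, that its point stabilizers are finitely generated, and that
\[
H_1(Q;\Zh)=H_2(Q;\Zh)=0.
\]
Then $M_N(\Gamma)$ is a finitely presented simple group for every $N\ge 12$.
\end{introthm}

The plan of the proof is the one familiar from Steinberg groups: write down a group with finitely many relations, use spare indices to show that a kernel is central, and then control the Schur multiplier. See \cite[Section 5]{Mil71} and \cite{KM99} for the case of rings. Here, two facts replace rescaling. First, the group of locally constant functions from $\{0,1\}^\Omega$ to a superperfect group is defined by relations that involve only three coordinates at a time (Lemma~\ref{lemma:three}). Second, $\Gamma$ is transitive on triples of coordinates, so finitely many of these relations imply the rest. The Schur multiplier is computed with a theorem of Xin Li \cite{Li25}.

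\subsubsection*{\textbf{Sofic Groups}}
Cornulier \cite{Cor11} gave the first sofic group that is not a limit of amenable groups in the space of marked groups. Our F\o lner sets show that this can happen for a simple group.

\begin{introthm}[Corollary \ref{cor:sofic}]\label{main:sofic}
For $n\ge3$, the finitely presented simple group $G_n$ is sofic, but it is not a limit of amenable groups.
\end{introthm}

\subsection*{Structure of the Paper}
Section~\ref{sec:background} collects what we need about central sequences and central extensions. In Section~\ref{sec:groups} we define the groups $M_N(\Gamma)$ and establish their simplicity. Theorem~\ref{main:McDuff} is proved in Section~\ref{sec:McDuff} and Theorem~\ref{main:fp} in Section~\ref{sec:fp}. In Section~\ref{sec:examples} we specialize to Houghton groups and prove Theorem~\ref{main:examples} and Theorem~\ref{main:sofic}.

\section{Background on von Neumann Algebras and Central Extensions}\label{sec:background}

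\subsection{Central Sequences}
For a countable group $G$, we write $u_g$ for the canonical unitaries of $L(G)$ and $\tr$ for its trace, and we set $\norm{x}_2=\tr(x^*x)^{1/2}$. The algebra $L(G)$ is a II$_1$ factor when $G$ is non-trivial and ICC. A norm-bounded sequence $(v_m)$ in $L(G)$ is \emph{central} if $\norm{[v_m,y]}_2\to0$ for all $y\in L(G)$, and it suffices to test this on the $u_g$. By \cite{McD70}, the factor is McDuff if and only if it has central sequences $(v_m)$ and $(w_m)$ with $\norm{[v_m,w_m]}_2\not\to0$.

\begin{lemma}[{\cite[Section 4.1]{BD26}}]\label{lemma:exp}
Let $x_m\in L(G)$ be self-adjoint, with no bound assumed on their operator norms. If $\norm{u_gx_mu_g^*-x_m}_2\to0$ for all $g\in G$, then $(e^{itx_m})$ is a central sequence for every $t>0$.
\end{lemma}
\begin{proof}
For self-adjoint $x,y$ we have $e^{itx}-e^{ity}=i\int_0^te^{isx}(x-y)e^{i(t-s)y}\,ds$, and hence $\norm{e^{itx}-e^{ity}}_2\le t\norm{x-y}_2$. Take $x=u_gx_mu_g^*$ and $y=x_m$.
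\end{proof}

\subsection{Central Extensions}\label{sec:central}
A group $K$ is \emph{superperfect} if $H_1(K;\Z)=H_2(K;\Z)=0$. By the K\"unneth formula, a finite product of superperfect groups is superperfect.

\begin{lemma}\label{lemma:lift}
Let $E\to H$ be a central extension and $K\to H$ a homomorphism. If $K$ is perfect, there is at most one lift $K\to E$. If $K$ is superperfect, there is exactly one.
\end{lemma}
\begin{proof}
Let $Z$ be the kernel. Two lifts differ by a homomorphism $K\to Z$. The obstruction to lifting lies in $H^2(K;Z)$, which vanishes for superperfect $K$ by the universal coefficient theorem.
\end{proof}

Write $[N]=\{1,\dots,N\}$. For $N\ge8$, let $P$ be Schur's double cover of $\alt(N)$. It is superperfect, and it acts on $[N]$ through $\alt(N)$. For $I\subseteq[N]$ with $|I|\ge5$, the preimage $P_I$ of $\alt(I)$ is perfect. In particular, no proper subgroup of $P_I$ maps onto $\alt(I)$. Every $3$-cycle $(i\,j\,l)$ has a unique lift of order three, which we denote by the same symbol. By uniqueness, $\tau(i\,j\,l)\tau^{-1}=(\tau i\;\tau j\;\tau l)$ for all $\tau\in P$.

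\section{Full Groups from Permutation Groups}\label{sec:groups}

In this section, we define the groups $M_N(\Gamma)$ and show that a homological condition on $Q$ makes them simple and superperfect.

\subsection{Basics on the Groups}
Fix $\Omega$, $\Gamma$ and $Q$ as in the introduction. We call the elements of $\Omega$ \emph{sites}. Set
\[
X=\{0,1\}^\Omega,\qquad \Lambda=\Big(\bigoplus_\Omega\Z/2\Big)\rtimes\Gamma .
\]
The group $\Lambda$ acts on $X$: the direct sum flips finitely many digits, and $\Gamma$ permutes the sites. For finite $F\subset\Omega$, put $\Lambda_F=(\Z/2)^F\rtimes\sym(F)$. The union of these finite groups is the kernel of the natural map $\Lambda\to Q$.

Let $Y=X\times[N]$, and call $X\times\{i\}$ the $i$-th \emph{level}. A \emph{cylinder over $F$} is a subset of $X$, or of one level, obtained by prescribing the digits on $F$. Let $\nu$ be the measure on $Y$ which is the uniform Bernoulli probability measure on each level. A \emph{local bijection} is a homeomorphism between clopen subsets of $Y$ which, near each point, has the form $(x,i)\mapsto(\lambda x,j)$ for some $\lambda\in\Lambda$.

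\begin{definition}\label{def:M}
The group $M_N(\Gamma)$ consists of all local bijections from $Y$ onto $Y$. Equivalently, it is the topological full group of $\Lambda\times\Z/N$ acting on $Y$, where $\Z/N$ rotates the levels.
\end{definition}

\begin{lemma}\label{lemma:basic}
\leavevmode
\begin{enumerate}
\item If $\lambda\in\Lambda$ fixes a non-empty open subset of $X$ pointwise, then $\lambda\in\Lambda_F$ for some finite $F$.
\item The action of $\Lambda\times\Z/N$ on $Y$ is minimal, and its finite invariant measures are the multiples of $\nu$.
\item If $U,V\subseteq Y$ are clopen and $\nu(U)\le\nu(V)$, then there is a local bijection from $U$ onto a subset of $V$. It is onto $V$ if $\nu(U)=\nu(V)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), let $\lambda$ fix a cylinder over $F$ pointwise, where $F$ contains every site that $\lambda$ flips. Suppose its permutation part $\gamma$ has infinite support. Then there is a site $a$ with $\gamma a\ne a$ and $a,\gamma a\notin F$. A point $x$ of the cylinder with $x_a\neq x_{\gamma a}$ is moved by $\lambda$, a contradiction.

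For (2) and (3), note that flips and rotations of levels permute the cylinders over a given $F$ transitively, and that any two clopen sets are unions of cylinders over a common $F$.
\end{proof}

A \emph{$k$-frame} over a non-empty clopen set $U\subseteq X$ is a list of $k$ maps $\varphi_r:U\to Y$, of the form $\varphi_r(x)=(\lambda_rx,i_r)$, with pairwise disjoint images. It defines a homomorphism $\sym(k)\to M_N(\Gamma)$, in which $\sigma$ sends $\varphi_r(x)$ to $\varphi_{\sigma(r)}(x)$ and fixes all other points. By a \emph{$3$-cycle} in $M_N(\Gamma)$ we mean the image of $(1\,2\,3)$ for some $3$-frame. Note that a $3$-cycle is supported on at most three levels.

If $U$ is partitioned into clopen pieces, then a $3$-cycle over $U$ is the product of its restrictions to the pieces. Given finitely many elements $g\in M_N(\Gamma)$, we can choose the partition so fine that each list $(g\varphi_r)_r$ is a frame over each piece. The conjugate by $g$ of each restriction is then again a $3$-cycle. In particular, the $3$-cycles generate a normal subgroup.

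\subsection{Homology and Simplicity}
Let $\cG$ be the groupoid of germs of the action of $\Lambda\times\Z/N$ on $Y$, so that $M_N(\Gamma)$ is the topological full group of $\cG$. By Lemma~\ref{lemma:basic}(1), the germ of $\lambda$ at a point determines the image of $\lambda$ in $Q$. This gives a continuous homomorphism $\rho:\cG\to Q$. A germ is determined by its source, its range and its image under $\rho$, so $\cG$ is Hausdorff. The kernel of $\rho$ is the AF equivalence relation in which $(x,i)\sim(x',j)$ when $x$ and $x'$ differ at finitely many sites.

\begin{lemma}\label{lemma:homology}
For all $k\geq0$, we have $H_k(\cG)\cong H_k(Q;\Zh)$, with trivial action on the coefficients.
\end{lemma}
\begin{proof}
We use three facts from \cite[Sections 3 and 4]{Mat12}. There is a spectral sequence
\[
H_p\big(Q;H_q(\cG\times_\rho Q)\big)\Longrightarrow H_{p+q}(\cG),
\]
where $\cG\times_\rho Q$ is the skew product. Homology is unchanged by restriction to a clopen set meeting every orbit. Finally, the homology of an AF groupoid is its dimension group, concentrated in degree zero.

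The set $Y\times\{1\}$ meets every orbit of the skew product because $\Lambda\to Q$ is onto, and the restriction to this set is $\ker\rho$. The measure $\nu$ identifies the dimension group of $\ker\rho$ with $\Zh$. Hence $H_q(\cG\times_\rho Q)=0$ for $q>0$, and integration against the product of $\nu$ with counting measure identifies $H_0(\cG\times_\rho Q)$ with $\Zh$. This product measure is $Q$-invariant, so $Q$ acts trivially on $H_0$.
\end{proof}

An ample groupoid with compact unit space has \emph{comparison} if, whenever $U$ and $V$ are non-empty clopen sets with $\mu(U)<\mu(V)$ for all invariant probability measures $\mu$, some compact open bisection carries $U$ into $V$. By Lemma~\ref{lemma:basic}, our groupoid $\cG$ is minimal and has comparison. We need the following two results.

\begin{theorem}[{\cite[Theorems A and B]{Li25}}]\label{thm:Li}
Let $\mathcal H$ be a minimal ample groupoid with comparison whose unit space is a Cantor set. There is a connective spectrum $\mathbb K$ whose homology is $H_*(\mathcal H)$, and such that the topological full group of $\mathcal H$ has the same integral homology as the base component $\Omega_0^\infty\mathbb K$ of its infinite loop space.
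\end{theorem}

\begin{theorem}[{\cite[Theorem 4.1]{Nek19}}]\label{thm:Nek}
For a minimal groupoid of germs on a Cantor set, the subgroup of the topological full group generated by the $3$-cycles is simple.
\end{theorem}

\begin{theorem}[Theorem \ref{main:fp}]\label{thm:simple}
Suppose $H_1(Q;\Zh)=H_2(Q;\Zh)=0$. Then for every $N\ge1$, the group $M_N(\Gamma)$ is superperfect, generated by $3$-cycles, and simple.
\end{theorem}
\begin{proof}
Let $\mathbb K$ be the spectrum of Theorem~\ref{thm:Li} for $\cG$. By Lemma~\ref{lemma:homology}, we have $H_0(\mathbb K)=\Zh$ and $H_1(\mathbb K)=H_2(\mathbb K)=0$. Hence $H_0(\mathbb K;\Z/2)=H_1(\mathbb K;\Z/2)=0$. The first stable homotopy groups of spheres are $\pi_0^s=\Z$ and $\pi_1^s=\pi_2^s=\Z/2$. Thus the Atiyah--Hirzebruch spectral sequence $H_p(\mathbb K;\pi_q^s)\Rightarrow\pi_{p+q}(\mathbb K)$ vanishes in total degrees $1$ and $2$. So $\Omega_0^\infty\mathbb K$ is $2$-connected, and $M_N(\Gamma)$ is superperfect.

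Let $A$ be the normal subgroup generated by the $3$-cycles. Call an element a \emph{swap} if it exchanges two disjoint clopen sets by a local bijection and its inverse, and fixes everything else. A swap is a product of transpositions of $2$-frames over cylinders. Split such a cylinder in half along a new site, and identify the halves by flipping that site. The transposition then becomes a double transposition of a $4$-frame, which is a product of $3$-cycles. Hence every swap lies in $A$.

Now let $g$ be supported in a non-empty clopen set $O$. Choose clopen sets $U\subset O$ and $V\subset O\setminus(U\cup gU)$, each of measure $\nu(O)/4$, and a local bijection $\theta:gU\to V$. Let $h\in A$ be the swap along $\theta$ followed by the swap along $\theta g:U\to V$. Then $hg$ is supported in $O\setminus U$. Iterating, we see that every coset of $A$ has representatives supported in clopen sets of arbitrarily small measure. Given two cosets, we can conjugate one such representative by a swap to make the supports disjoint. So $M_N(\Gamma)/A$ is abelian, and it is trivial because $M_N(\Gamma)$ is perfect. Simplicity follows from Theorem~\ref{thm:Nek}.
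\end{proof}

\section{McDuff Factors}\label{sec:McDuff}

In this section, we prove the following.

\begin{theorem}[Theorem \ref{main:McDuff}]\label{thm:McDuff}
If $Q$ is amenable, then $L(M_N(\Gamma))$ is a McDuff II$_1$ factor.
\end{theorem}

Write $G=M_N(\Gamma)$ and $\Lambda'=\Lambda\times\Z/N$. The group $\Lambda'$ is amenable, since the kernel of $\Lambda\to Q$ is locally finite. We first find F\o lner sets, together with disjoint copies of $S_\infty$ indexed by them.

\begin{lemma}\label{lemma:Folner}
There are finite sets $\Phi_m\subset Y$, groups $R_m\cong S_\infty$, and embeddings $\iota_y:R_m\to G$ for $y\in\Phi_m$, with the following properties.
\begin{enumerate}
\item $|\Phi_m|\to\infty$, and $|g\Phi_m\setminus\Phi_m|/|\Phi_m|\to0$ for all $g\in G$.
\item For fixed $m$, the groups $\iota_y(R_m)$ have pairwise disjoint supports.
\item For each $g\in G$ and all large $m$, we have $g\,\iota_y(h)\,g^{-1}=\iota_{gy}(h)$ whenever $y,gy\in\Phi_m$ and $h\in R_m$.
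\end{enumerate}
\end{lemma}
\begin{proof}
By the Baire category theorem, some $z\in Y$ avoids the boundary of the fixed set of every element of $\Lambda'$. Then every element of $G$ that fixes $z$ fixes a neighborhood of $z$. Since $\Lambda'$ is amenable, its action on the orbit of $z$ has a F\o lner sequence $(\Phi_m)$. Each $g\in G$ agrees piecewise with finitely many elements of $\Lambda'$, so this is also a F\o lner sequence for $G$. We have $|\Phi_m|\to\infty$ because the groups $(\Z/2)^F$ act freely on $Y$. This proves (1).

Exhaust $G$ by an increasing sequence of finite sets $S_m$. For $y\in\Phi_m$, choose $\lambda_y\in\Lambda'$ with $\lambda_yz=y$. If $gy\in\Phi_m$, then $\lambda_{gy}^{-1}g\lambda_y$ fixes $z$ and hence a neighborhood of $z$. So there is a cylinder $U\ni z$, over some finite set $F$, such that the sets $\lambda_yU$ are pairwise disjoint and
\[
g\lambda_y|_U=\lambda_{gy}|_U\qquad\text{whenever } g\in S_m \text{ and } y,gy\in\Phi_m .
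\]
Let $R_m$ be $S_\infty(\Omega\setminus F)$, acting on $U$ by permuting sites and trivially outside $U$. Then $\iota_y(h)=\lambda_yh\lambda_y^{-1}$ satisfies (2) and (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:McDuff}]
First, $G$ is ICC. Indeed, a non-trivial $g$ moves some cylinder $C$ off itself. For each of the infinitely many $h$ supported in $C$, the commutator $hgh^{-1}g^{-1}$ agrees with $h$ on $C$. So the conjugates $hgh^{-1}$ are distinct.

Let $k=|\Phi_m|$. By Lemma~\ref{lemma:Folner}(2), the maps $\iota_y$ combine to an embedding $R_m^{\Phi_m}\to G$, and hence to a trace-preserving embedding $L(R_m)^{\bar\otimes\Phi_m}\to L(G)$. Since $L(R_m)$ is a II$_1$ factor, it contains a projection $q$ of trace $1/k$ and self-adjoint elements $a,b$ with
\[
a^2=b^2=q,\qquad ab=-ba,\qquad \tr(a)=\tr(b)=0 .
\]
Form the F\o lner sums
\[
x_m=\sum_{y\in\Phi_m}\iota_y(a),\qquad x_m'=\sum_{y\in\Phi_m}\iota_y(b).
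\]
In each sum, the terms are pairwise orthogonal and have $2$-norm $k^{-1/2}$. Fix $g\in G$ and let $m$ be large. By Lemma~\ref{lemma:Folner}(3), all but $|g\Phi_m\setminus\Phi_m|$ of the terms of $u_gx_mu_g^*$ cancel against terms of $x_m$. Therefore
\[
\norm{u_gx_mu_g^*-x_m}_2\le2\left(\frac{|g\Phi_m\setminus\Phi_m|}{|\Phi_m|}\right)^{1/2}\longrightarrow0,
\]
and likewise for $x'_m$. By Lemma~\ref{lemma:exp}, the unitaries $v_m=e^{i\pi x_m/2}$ and $w_m=e^{i\pi x'_m/2}$ form central sequences.

The terms of each sum commute, so
\[
v_m=\prod_{y\in\Phi_m}\iota_y(1-q+ia),\qquad w_m=\prod_{y\in\Phi_m}\iota_y(1-q+ib).
\]
In each tensor factor, the multiplicative commutator equals $1-q+abab=1-2q$. Hence
\[
\tr(v_mw_mv_m^*w_m^*)=\Big(1-\frac2k\Big)^k\longrightarrow e^{-2}.
\]
It follows that $\norm{[v_m,w_m]}_2^2\to2-2e^{-2}>0$, so $L(G)$ is McDuff.
\end{proof}

\section{Finite Presentability}\label{sec:fp}

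This section is devoted to the following theorem. Amenability plays no role in it.

\begin{theorem}[Theorem \ref{main:fp}]\label{thm:fp}
Suppose that $\Gamma$ is finitely presented with finitely generated point stabilizers, and that $H_1(Q;\Zh)=H_2(Q;\Zh)=0$. Then $M_N(\Gamma)$ is finitely presented for every $N\ge12$.
\end{theorem}

We assume these hypotheses throughout the section and write $G=M_N(\Gamma)$. We will define a finitely presented group $\hG$ with a homomorphism $p:\hG\to G$, and then construct a homomorphic section of $p$. This suffices, since a retract of a finitely presented group is finitely presented.

\subsection{Relations on Three Sites}
Let $P$ be the double cover of $\alt(N)$ from Section~\ref{sec:central}, and let $B=C(X,P)$ be the group of locally constant functions $X\to P$. For $\sigma\in P$ and clopen $U\subseteq X$, let $\sigma_U\in B$ be the function equal to $\sigma$ on $U$ and to $1$ elsewhere. The group $\Lambda$ acts on $B$, with $\lambda\cdot\sigma_U=\sigma_{\lambda U}$.

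For finite $F\subset\Omega$, let $B_F\le B$ consist of the functions that depend only on the digits in $F$, and write $B_a=B_{\{a\}}$. Each $B_F$ is a finite power of $P$ and hence is superperfect. Since $P$ is perfect and
\[
[\sigma_U,\tau_V]=[\sigma,\tau]_{U\cap V},
\]
the group $B_F$ is generated by the $B_a$ with $a\in F$, provided $F\neq\emptyset$. The same argument applies with any perfect subgroup of $P$ in place of $P$.

\begin{lemma}\label{lemma:three}
Let $H$ be a group, and let $\beta_a:B_a\to H$ be a homomorphism for each $a\in\Omega$. Suppose that for every three-element set $F$, the maps $\beta_a$ with $a\in F$ extend to a homomorphism on $B_F$. Then the maps $\beta_a$ extend to a unique homomorphism $\beta:B\to H$.
\end{lemma}
\begin{proof}
For non-empty $F$, an extension $\beta_F:B_F\to H$ is unique if it exists, so the extensions are automatically compatible. They exist for $|F|\le3$. It therefore suffices to construct $\beta_{F\cup\{a\}}$ from $\beta_F$, where $F$ is non-empty and $a\notin F$.

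For $f\in B_F$ and $\epsilon\in\{0,1\}$, let $f^\epsilon$ be the function equal to $f$ on $\{x_a=\epsilon\}$ and to $1$ elsewhere. The map $(f,g)\mapsto f^0g^1$ identifies $B_F\times B_F$ with $B_{F\cup\{a\}}$. Define
\[
D_\epsilon=\big\langle\,\beta_{\{a,b\}}(f^\epsilon)\;:\;b\in F,\ f\in B_b\,\big\rangle\le H .
\]
If $f\in B_b$ and $g\in B_c$, then $f^0$ and $g^1$ are commuting elements of $B_{\{a,b,c\}}$. By hypothesis, $D_0$ and $D_1$ therefore commute. So $Z=D_0\cap D_1$ is central in $D_0D_1$, and
\[
D_0D_1/Z=(D_0/Z)\times(D_1/Z).
\]
For $b\in F$ and $f\in B_b$, we have $\beta_F(f)=\beta_{\{a,b\}}(f^0)\,\beta_{\{a,b\}}(f^1)$. Thus $\beta_F$ takes values in $D_0D_1$. Composing with the projections gives homomorphisms $B_F\to D_\epsilon/Z$, and by Lemma~\ref{lemma:lift} these lift to homomorphisms $\beta^\epsilon:B_F\to D_\epsilon$.

On the perfect group $B_b$, the homomorphisms $\beta^\epsilon$ and $f\mapsto\beta_{\{a,b\}}(f^\epsilon)$ agree modulo $Z$, so they are equal. Now define $\beta_{F\cup\{a\}}(f^0g^1)=\beta^0(f)\beta^1(g)$. This is a homomorphism, and it restricts to $\beta_{\{a,b\}}$ on $B_{\{a,b\}}$ for every $b\in F$.
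\end{proof}

\subsection{A Finitely Presented Group}
Since $\Gamma$ contains $S_\infty(\Omega)$, it acts transitively on $k$-tuples of distinct sites for every $k$. Cornulier \cite{Cor06} proved that a permutational wreath product of finitely presented groups is finitely presented if the action has finitely generated stabilizers and finitely many orbits on pairs. Hence $\Lambda$ is finitely presented.

Fix a site $o$, and let $\Lambda(o)=(\bigoplus_\Omega\Z/2)\rtimes\Gamma_o$, where $\Gamma_o$ is the stabilizer of $o$. This group preserves $B_o$. It is finitely generated, because $\Gamma_o$ is finitely generated and has two orbits on $\Omega$.

For $\lambda\in\Lambda$, let $\lambda^{(j)}$ denote its copy in the $j$-th factor of $\Lambda^N$, and let $\delta(\lambda)=\lambda^{(1)}\cdots\lambda^{(N)}$. We define $\hG$ as the quotient of the free product $\Lambda^N*B_o$ by four families of relations. Write $\beta_o:B_o\to\hG$ for the natural map. The first family is the following.
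\begin{enumerate}[label=(R\arabic*)]
\item $\delta(\lambda)\beta_o(f)\delta(\lambda)^{-1}=\beta_o(\lambda\cdot f)$ for all $\lambda\in\Lambda(o)$ and $f\in B_o$.
\end{enumerate}
Because of (R1), there are well-defined homomorphisms $\beta_a:B_a\to\hG$, one for each site $a$, given by $\beta_a(\lambda\cdot f)=\delta(\lambda)\beta_o(f)\delta(\lambda)^{-1}$ for any $\lambda$ whose permutation part sends $o$ to $a$. Fix a set $F_0=\{o,o',o''\}$ of three distinct sites. The remaining families are the following.
\begin{enumerate}[label=(R\arabic*),start=2]
\item The maps $\beta_a$ with $a\in F_0$ extend to a homomorphism $\beta_{F_0}:B_{F_0}\to\hG$.
\item For all $j\in[N]$ and $\lambda\in\Lambda$, the element $\lambda^{(j)}$ commutes with $\beta_o(f)$ whenever $f\in B_o$ takes values in $P_{[N]\setminus\{j\}}$.
\item For all $j\in[N]$ and $\sigma\in P$, the transposition $(o\;o')^{(j)}$ commutes with $\beta_{F_0}(\sigma_V)$, where $V=\{x:x_o=x_{o'}\}$.
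\end{enumerate}
The groups $B_o$ and $B_{F_0}$ are finite, and in (R1) and (R3) it is enough to let $\lambda$ run over a finite generating set. Hence $\hG$ is finitely presented.

Let $\lambda^{(j)}$ act on $Y$ as $\lambda$ on level $j$ and trivially elsewhere, and let $f\in B$ act by $(x,i)\mapsto(x,f(x)i)$. All four families of relations hold for these homeomorphisms. In (R3) and (R4), this is because the two elements have disjoint supports. We thus obtain a homomorphism $p:\hG\to G$.

\begin{lemma}\label{lemma:rules}
The maps $\beta_a$ extend to a homomorphism $\beta:B\to\hG$, and $p\beta$ is the action of $B$ just described. Moreover, the following hold for all $\lambda\in\Lambda$ and $j\in[N]$.
\begin{enumerate}
\item $\delta(\lambda)\beta(f)\delta(\lambda)^{-1}=\beta(\lambda\cdot f)$ for all $f\in B$.
\item $\lambda^{(j)}$ commutes with $\beta(f)$ whenever $f\in B$ takes values in $P_{[N]\setminus\{j\}}$.
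\item If $\lambda$ fixes a clopen set $W\subseteq X$ pointwise, then $\lambda^{(j)}$ commutes with $\beta(\sigma_W)$ for all $\sigma\in P$.
\end{enumerate}
\end{lemma}
\begin{proof}
Conjugating by $\delta(\Gamma)$, we see that (R2) holds for every triple of sites, (R3) for every site, and (R4) for every pair of sites. So $\beta$ exists by Lemma~\ref{lemma:three}. The description of $p\beta$ and statement (1) hold on the groups $B_a$, which generate $B$. Since $P_{[N]\setminus\{j\}}$ is perfect, the functions with values in this group are generated by those depending on a single site. This gives (2).

For (3), we may assume $W\ne\emptyset$. By Lemma~\ref{lemma:basic}(1), there is a finite set $F$ such that $\lambda\in\Lambda_F$ and $W$ is a union of cylinders over $F$. It suffices to treat one such cylinder. After conjugating by $\delta(v)$ for a suitable $v\in(\Z/2)^F$, we may assume that all the prescribed digits of $W$ are $0$. Then $\lambda\in\sym(F)$, so it suffices to treat a transposition $\lambda=(a\;b)$ with $a,b\in F$.

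In this case, $W$ is contained in $V=\{x:x_a=x_b\}$. The element $\lambda^{(j)}$ commutes with $\beta(\sigma_V)$ for $\sigma\in P$ by (R4), and with $\beta(\tau_W)$ for $\tau\in P_{[N]\setminus\{j\}}$ by (2). Hence it commutes with the image under $\beta$ of
\[
\sigma_V\tau_W\sigma_V^{-1}=(\sigma\tau\sigma^{-1})_W .
\]
The elements $\sigma\tau\sigma^{-1}$ generate $P$, which proves (3).
\end{proof}

\subsection{Lifting Elements Supported on Few Levels}
Call $I\subseteq[N]$ \emph{admissible} if $5\le|I|\le N-2$. Let $G_I\le G$ be the subgroup of elements supported on $X\times I$. It is isomorphic to $M_{|I|}(\Gamma)$, so by Theorem~\ref{thm:simple} it is superperfect and generated by $3$-cycles. Let $\hG_I\le\hG$ be generated by $\beta(C(X,P_I))$ and the elements $\lambda^{(i)}$ with $\lambda\in\Lambda$ and $i\in I$. Finally, let $E_I$ be the normal closure of $\beta(C(X,P_I))$ in $\hG_I$.

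\begin{proposition}\label{prop:few}
If $I$ is admissible, then $p:E_I\to G_I$ is a central extension.
\end{proposition}
\begin{proof}
Clearly $p(E_I)\le G_I$. If a $3$-frame over $U$ uses three distinct levels of $I$, then its $3$-cycle is the image of a conjugate of some $\beta(\sigma_U)$ by an element of $\Lambda^I$. So it lies in $p(E_I)$. Given an arbitrary $3$-frame $(\varphi_1,\varphi_2,\varphi_3)$ with levels in $I$, extend it to a $5$-frame by the maps $x\mapsto(x,i')$ and $x\mapsto(x,i'')$, where $i',i''\in I$ are distinct levels that it does not use. The cycles $(r\;4\;5)$ with $r\le3$ generate $\alt(5)$, and each of them uses three distinct levels. Hence $p(E_I)$ contains all $3$-cycles of $G_I$, and $p(E_I)=G_I$.

To prove centrality, fix distinct levels $j,l\notin I$. For clopen $U\subseteq X$, $\lambda\in\Lambda$ and $i\in I$, define
\[
c(U,\lambda,i)=\lambda^{(i)}\,\beta\big((i\,j\,l)_U\big)\,(\lambda^{(i)})^{-1}.
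\]
We think of this element as recording the map $x\mapsto(\lambda x,i)$ on $U$. It has the following properties.
\begin{enumerate}[label=(\alph*)]
\item If $U=U'\sqcup U''$, then $c(U,\lambda,i)=c(U',\lambda,i)\,c(U'',\lambda,i)$.
\item If $\lambda|_U=\lambda'|_U$, then $c(U,\lambda,i)=c(U,\lambda',i)$.
\item For $\mu\in\Lambda$ and $k\in I$, conjugation by $\mu^{(k)}$ sends $c(U,\lambda,i)$ to $c(U,\mu\lambda,i)$ if $k=i$, and fixes it if $k\neq i$.
\item If $f\in C(X,P_I)$ has the constant value $\tau$ on $\lambda U$, then conjugation by $\beta(f)$ sends $c(U,\lambda,i)$ to $c(U,\lambda,\tau i)$.
\end{enumerate}
Property (a) is immediate, (b) follows from Lemma~\ref{lemma:rules}(3), and (c) follows from Lemma~\ref{lemma:rules}(2). For (d), let $t=\lambda^{(j)}\lambda^{(l)}$. Parts (1) and (2) of Lemma~\ref{lemma:rules} give, for every $i\in I$,
\[
c(U,\lambda,i)=t^{-1}\,\beta\big((i\,j\,l)_{\lambda U}\big)\,t .
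\]
The element $t$ commutes with $\beta(f)$ by Lemma~\ref{lemma:rules}(2), and $f\,(i\,j\,l)_{\lambda U}f^{-1}=(\tau i\;j\;l)_{\lambda U}$ in $B$. This proves (d).

Now let $w\in\hG_I$ satisfy $p(w)=1$, and write $w$ as a word in elements $\mu^{(k)}$ and $\beta(f)$ as above. Fix $U$ and $i\in I$. By compactness, we can partition $U$ into clopen pieces $U'$ so small that, as we conjugate $c(U',1,i)$ by the letters of $w$ one at a time, either (c) or (d) applies at every step. At each step, the recorded map is composed with the image of that letter under $p$. We end with
\[
w\,c(U',1,i)\,w^{-1}=c(U',\lambda',i'),\qquad\text{where } p(w)(x,i)=(\lambda'x,i')\text{ for all }x\in U'.
\]
Since $p(w)=1$, we have $i'=i$ and $\lambda'|_{U'}=\mathrm{id}$. By (b) and (a), the element $w$ commutes with $c(U,1,i)=\beta((i\,j\,l)_U)$.

The elements $(i\,j\,l)$ with $i\in I$ generate $P_{I\cup\{j,l\}}$, since their images generate $\alt(I\cup\{j,l\})$. As $U$ was arbitrary, $w$ centralizes $\beta(C(X,P_I))$. The kernel of $p$ on $\hG_I$ is normal in $\hG_I$, so it also centralizes the normal closure $E_I$.
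\end{proof}

By Lemma~\ref{lemma:lift}, there is a unique homomorphic section $s_I:G_I\to E_I$ of $p$. If $I\subseteq J$ are admissible, then $E_I\le E_J$. So $s_I$ and $s_J|_{G_I}$ both lift the inclusion $G_I\to G_J$ to the central extension $E_J$, and they are equal because $G_I$ is perfect.

It follows that for $g\in G$ supported on at most $N-2$ levels, the element
\[
s(g):=s_I(g)
\]
does not depend on the admissible set $I$ with $g\in G_I$. Indeed, let $L$ be the set of levels that meet the support of $g$, and let $I,I'\supseteq L$ be admissible. If $|L|\ge5$, both values equal $s_L(g)$. Otherwise, shrink $I$ and $I'$ to five-element sets containing $L$. Their union has at most $10\le N-2$ elements, so it is admissible and both values can be computed there.

\subsection{Lifting the Whole Group}

\begin{proof}[Proof of Theorem \ref{thm:fp}]
Let $E\le\hG$ be generated by the elements $s(c)$, where $c$ runs over the $3$-cycles of $G$. By Theorem~\ref{thm:simple}, we have $p(E)=G$. We claim that the kernel of $p|_E$ is central in $E$.

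Any two $3$-cycles $c$ and $d$ are jointly supported on at most six levels, so they lie in a common $G_I$ with $I$ admissible. Hence
\begin{equation}\label{eq:conj}
s(c)\,s(d)\,s(c)^{-1}=s(cdc^{-1}).
\end{equation}
Let $w\in E$ satisfy $p(w)=1$. Inverses of $3$-cycles are $3$-cycles, so we can write $w=s(c_r)\cdots s(c_1)$. Put $g_k=c_k\cdots c_1$, so that $g_r=1$. Given a $3$-cycle $d$ over $U$, partition $U$ so finely that for each restriction $d'$ of $d$, all the conjugates $g_kd'g_k^{-1}$ are $3$-cycles. Applying \eqref{eq:conj} $r$ times gives
\[
w\,s(d')\,w^{-1}=s(g_rd'g_r^{-1})=s(d').
\]
The restrictions $d'$ are supported on the same levels as $d$, so $s(d)$ is the product of the $s(d')$. Thus $w$ commutes with $s(d)$, which proves the claim.

Since $G$ is superperfect, Lemma~\ref{lemma:lift} shows that the central extension $E\to G$ splits. Therefore $G$ is a retract of the finitely presented group $\hG$.
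\end{proof}

\section{Examples from Houghton Groups}\label{sec:examples}

In this section, we apply the preceding results with $\Omega=\{1,\dots,n\}\times\N$, the union of $n$ rays. Let $\Gamma_n$ be the group of permutations $\gamma$ of $\Omega$ for which there are $\pi\in\sym(n)$ and $d_1,\dots,d_n\in\Z$ with
\[
\gamma(k,j)=(\pi(k),j+d_k)\qquad\text{for all $k$ and all large $j$}.
\]
The elements with $\pi=1$ form the Houghton group $H_n$, which has index $n!$ in $\Gamma_n$. The group of germs at infinity is
\[
Q_n=\Big\{d\in\Z^n:\sum_kd_k=0\Big\}\rtimes\sym(n),
\]
the affine Coxeter group of type $\widetilde A_{n-1}$. We define $G_n=M_1(\Gamma_n)$.

\begin{lemma}\label{lemma:levels}
The groups $G_n$ and $M_{16}(\Gamma_n)$ are conjugate by a homeomorphism $X\to X\times[16]$.
\end{lemma}
\begin{proof}
A homeomorphism of $X$ lies in $G_n$ exactly when it has the following form near each point. It reads the digits on a finite set $F$, writes digits on a finite set $F'$ with $|F'|=|F|$, and carries the other digits along a bijection $\Omega\setminus F\to\Omega\setminus F'$ that eventually translates each ray onto a ray. This is also the description of $G_n$ given in the introduction.

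Use the first four sites of the first ray to record a level in $[16]$. The remaining sites again form $n$ rays, so this identifies $X$ with $X\times[16]$. After shrinking the neighborhood, we may assume that $F$ and $F'$ both contain these four sites. The description above then becomes the definition of $M_{16}(\Gamma_n)$.
\end{proof}

The next lemma uses the edge-coloring argument of van Douwen, in the form found in \cite{EM13}.

\begin{lemma}\label{lemma:free}
Let $n\geq 2$. For every cylinder $C\subseteq X$, the elements of $G_n$ supported in $C$ form a group containing $\Z/2*\Z/2*\Z/2$.
\end{lemma}
\begin{proof}
Choose tails of the first two rays that avoid the sites defining $C$, and identify their union with $\Z$. Let $h\in H_n$ shift this line by two steps, so that $(hx)_k=x_{k+2}$ for $k\in\Z$, and fix all other sites. Then $hC=C$. Let $e_1,e_2,e_3$ be the words $01,10,11$, and set
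\[
W_r=\{x\in C: x_0x_1=e_r,\ x_2x_3\neq e_r\}.
\]
The sets $W_r$ and $hW_r$ are disjoint. Let $t_r\in G_n$ be the swap that acts as $h$ on $W_r$ and as $h^{-1}$ on $hW_r$.

Suppose $k\geq1$ and $r_1,\dots,r_k\in\{1,2,3\}$ have no two consecutive terms equal. Choose $x\in C$ that reads $e_{r_1}\cdots e_{r_k}$ at the positions $0,\dots,2k-1$ and is $0$ on the rest of the line. Then $t_{r_k}\cdots t_{r_1}x=h^kx\neq x$. So no reduced word in the involutions $t_1,t_2,t_3$ is trivial.
\end{proof}

\begin{theorem}[Theorem \ref{main:examples}]\label{thm:examples}
For $n\ge3$, the group $G_n$ is finitely presented, simple and C$^*$-simple, it contains a non-abelian free group, and $L(G_n)$ is a McDuff factor. The groups $G_n$ are pairwise non-isomorphic.
\end{theorem}
\begin{proof}
Brown \cite{Bro87} proved that $H_n$ is finitely presented for $n\ge3$, so $\Gamma_n$ is too. A point stabilizer in $\Gamma_n$ contains the corresponding stabilizer in $H_n$ with finite index, and the latter is isomorphic to $H_n$. So point stabilizers are finitely generated. The abelianization of a finitely generated Coxeter group is an elementary abelian $2$-group, and so is its Schur multiplier \cite{How88}. Hence $H_1(Q_n;\Zh)=H_2(Q_n;\Zh)=0$. By Theorem~\ref{thm:simple}, Theorem~\ref{thm:fp} and Lemma~\ref{lemma:levels}, the group $G_n$ is simple and finitely presented.

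Since $Q_n$ is virtually abelian, $L(G_n)$ is McDuff by Theorem~\ref{thm:McDuff}. Lemma~\ref{lemma:free} provides a non-abelian free subgroup supported in any given cylinder. Le Boudec and Matte Bon \cite{LM18} proved that a countable group of homeomorphisms of a Hausdorff space is C$^*$-simple if, for every non-empty open set, the subgroup supported in that set is non-amenable. So $G_n$ is C$^*$-simple.

Finally, the subgroup of $G_n$ supported in a cylinder acts minimally on that cylinder. For groups of homeomorphisms of the Cantor set with this property, Rubin's theorem \cite{Rub89} says that every isomorphism is induced by a homeomorphism. In particular, an isomorphism preserves the collection of groups of germs at points. For $G_n$, each group of germs embeds in $Q_n$ via $\rho$, and the one at the all-zero point is $Q_n$ itself. Thus the largest Hirsch length of a group of germs is $n-1$, and this determines $n$.
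\end{proof}

By Effros's theorem, the groups $G_n$ are inner amenable, so both parts of Question~\ref{ques:main} have a positive answer. Since $G_n$ is the topological full group of an action of an amenable group, \cite[Section 4]{KT23} shows that it is also stable in the sense of Jones and Schmidt.

\begin{corollary}[Theorem \ref{main:sofic}]\label{cor:sofic}
For $n\ge3$, the group $G_n$ is sofic and is not a limit of amenable groups in the space of marked groups.
\end{corollary}
\begin{proof}
Let $\Phi_m$ be as in Lemma~\ref{lemma:Folner}. For $g\in G_n$, extend the restriction of $g$ to $\Phi_m\cap g^{-1}\Phi_m$ to a permutation of $\Phi_m$. By the F\o lner condition, this defines a homomorphism from $G_n$ to a metric ultraproduct of the groups $\sym(\Phi_m)$ with their normalized Hamming metrics. Flipping a single site fixes no point of $X$, so the homomorphism is non-trivial. By simplicity it is injective, and hence $G_n$ is sofic \cite{ES05}.

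Since $G_n$ is finitely presented, every marked group sufficiently close to it is a non-trivial quotient of it. Such a quotient is $G_n$ itself, which is not amenable.
\end{proof}

\begin{remark}
Allowing the rays to be permuted is essential. For $\Gamma=H_n$, we have $Q=\Z^{n-1}$, and Lemma~\ref{lemma:homology} gives $H_2(\cG)\cong\Zh^{\binom{n-1}{2}}$ and $H_0(\cG;\Z/2)=0$. Let $D$ be the commutator subgroup of $M_N(H_n)$. By \cite[Corollary E]{Li25}, there is an exact sequence $H_2(D)\to H_2(\cG)\to H_0(\cG;\Z/2)$. So for $n\ge3$, the group $H_2(D)$ is not finitely generated, and $D$ is not finitely presented.
\end{remark}

\end{document}
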